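\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cx}{\mathbb C}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\oU}{\overline{\mathcal U}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\del}{\overline\partial}
\newcommand{\vir}{^{vir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{A natural Gromov-Witten virtual fundamental class in all genera and dimensions}
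\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gromov-Witten moduli spaces of a closed symplectic manifold, absolute or relative to a simple normal crossing divisor, carry exactly one virtual fundamental class that is correct on regular maps, invariant under deformations, and compatible with forgetting marked points. There is no restriction on the genus or the dimension. The class is computed by Ruan-Tian perturbations alone. An explicit cohomology class takes over the role of a Donaldson divisor, and no gluing theorem is used.
\end{abstract}

\maketitle

\section{Introduction}

Gromov-Witten invariants are obtained by evaluating cohomology classes on a virtual fundamental class (VFC) of the moduli space of stable maps. For closed symplectic manifolds this class has been constructed many times: by Kuranishi structures and related methods \cite{FO,LT,Si}, polyfolds \cite{HWZ}, implicit atlases \cite{Pa} and global Kuranishi charts \cite{AMS,HS}. These constructions rest on the analysis of degenerating curves and on much auxiliary structure, and they have to be compared one pair at a time (see \cite{Hi,IP3,Q}).

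Ionel and Parker \cite{IP1} proposed to characterize the VFC by naturality axioms, and to build it from Ruan-Tian perturbations \cite{RT} and Donaldson divisors, following the genus zero work of Cieliebak and Mohnke \cite{CM} (see also \cite{Ge}). Their Theorem~1.5 asserts existence and uniqueness for a pair $(X,V)$ and a class $A\neq0$ provided that
\begin{equation}\label{old}
g\le 1,\quad\text{or $X$ and all strata of $V$ have dimension at least 12.}
\end{equation}
The restriction comes from their fourth axiom, which equates the VFC with the one relative to a Donaldson divisor. Tehrani and Zinger \cite{TZ} showed that such an equality can fail in low dimensions, so this axiom cannot simply be extended.

In this paper we remove \eqref{old}. We replace the divisor axiom by compatibility with forgetting a marked point, the ``forgetting tails'' axiom of Behrend and Manin \cite{BM}, and show that this is enough both to construct the VFC and to determine it.

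\medskip

The setting, described fully in Section~\ref{S3}, is as follows. Let $X$ be a closed manifold and $V=V_1\cup\dots\cup V_N$ a union of closed codimension 2 submanifolds in general position; $V$ may be empty. A \emph{parameter} $p$ consists of a tame pair $(\omega,J)$, defining sections for the $V_i$ that are adapted to $J$, and a Ruan-Tian perturbation $\nu$. Fix $A\in H_2(X;\Z)$, a genus $g$, a number $n$ of marked points, and contact orders $s_{ji}\ge0$ of the $j$th point with $V_i$. We always assume that $A\ne0$ or $2g-2+n>0$. There is a compact moduli space $\oM^p=\oM^p_{A,g,n,s}(X,V)$ of expected dimension
\begin{equation}\label{dim}
d=2c_1(X)A-2A\cdot V+(\dim_\R X-6)(1-g)+2n .
\end{equation}
For $V=\emptyset$ it is the usual space of stable maps. In general it is the closed subset of stable maps that admit a log structure in the sense of Farajzadeh-Tehrani \cite{FT1}.

Let $\oM^p_\ell$ be the moduli space with $\ell$ extra marked points of contact order zero, and with the pulled-back perturbation. The forgetful map $\pi:\oM_\ell^p\to\oM^p$ has an integration map $\pi_!$ that lowers cohomological degree by $2\ell$. Call a marked curve \emph{fine} if it is stable and has no non-trivial automorphisms.

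\begin{defn}\label{defVFC}
A \emph{virtual fundamental class} for $(X,V)$ assigns to all $(A,g,n,s)$ and $p$ a rational \v Cech homology class $[\oM^p]\vir\in\check H_d(\oM^p;\Q)$, subject to three axioms.
\begin{itemize}
\item[\bf A1.] On the open set of regular maps with smooth fine domain and image not contained in $V$, the class restricts to the fundamental class.
\item[\bf A2.] For each smooth path $\gamma$ of parameters, $[\oM^{\gamma(0)}]\vir$ and $[\oM^{\gamma(1)}]\vir$ have the same image in the homology of the moduli space $\oM^\gamma$ over the path.
\item[\bf A3.] $\langle[\oM_1^p]\vir,\xi\rangle=\langle[\oM^p]\vir,\pi_!\xi\rangle$ for all $\xi\in\check H^{d+2}(\oM_1^p;\Q)$.
\end{itemize}
\end{defn}

Let $U_\ell^p\subset\oM_\ell^p$ be the open set of maps with fine domain. Ruan-Tian perturbations achieve transversality there, so compactly supported classes can be integrated over $U_\ell^p$ (Section~\ref{S4}). Our main result is the following.

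\begin{theorem}\label{main}
Every pair $(X,V)$ has exactly one virtual fundamental class. For each moduli space there are an integer $\ell$ and a class $\theta\in H_c^{2\ell}(U^p_\ell;\Q)$ such that
\begin{equation}\label{formula}
\langle[\oM^p]\vir,\xi\rangle=\int_{U^p_\ell}\theta\cup\pi^*\xi\qquad\text{for all }\xi\in\check H^d(\oM^p;\Q).
\end{equation}
The image of $\theta$ in the cohomology of $\oM_\ell^p$ is an explicit polynomial in pullbacks of $\psi$-classes and of classes on $X$.
\end{theorem}

Axiom A1 is deliberately weak. The class also restricts to the orbifold fundamental class near regular maps whose smooth domain is unstable or has automorphisms (Proposition~\ref{orb}).

Stabilization and evaluation define a map $se$ from $\oM^p$ to $\oM_{g,n}\times\prod_jV_{s_j}$. Here $V_{s_j}$ is the intersection of the $V_i$ with $s_{ji}>0$ (it is $X$ if there are none), and $\oM_{g,n}$ is a point in the unstable range.

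\begin{cor}\label{GW}
Let $(\omega,J)$ be a tame pair for which each $V_i$ is $J$-holomorphic. Then there are Gromov-Witten classes $GW_{A,g,n,s}(X,V)=se_*[\oM^p]\vir$ in all genera and dimensions, and they are invariant under smooth deformations of such pairs.
\end{cor}

\begin{proof}
By Lemma~\ref{adapt}, $(\omega,J)$ can be approximated by adapted structures, and two adapted structures in one deformation class are joined by a smooth path of adapted structures. Apply A2 and push forward by $se$.
\end{proof}

The divisor axiom of \cite{IP1} survives in the following form.

\begin{theorem}\label{div}
Fix an adapted structure on $(X,V\cup D)$, where $D$ is smooth, and take $\nu=0$ and $A\ne0$ with $k=A\cdot D\ge0$. Assume that all $J$-holomorphic maps to $D$ of genus at most $g$ and area at most $\omega(A)$ are constant. Let $\oM'$ be the moduli space relative to $V\cup D$ with $k$ extra points of simple contact with $D$, and let $\phi:\oM'\to\oM$ forget $D$ and these points. Then
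\[
\phi_*[\oM']\vir-k!\,[\oM]\vir
\]
is supported on the closed set $Y$ of maps that send a connected subcurve of arithmetic genus at least $2$ into $D$. In particular, it vanishes if $g\le1$.
\end{theorem}

For $V=\emptyset$, existence of a VFC is known from the work cited above; what is new is uniqueness in all genera and dimensions, together with the gluing-free formula \eqref{formula}. For $V\neq\emptyset$, the algebraic theory is due to \cite{AC,GS}. In the symplectic category there is Ionel's approach \cite{Io}, and B.~Parker's virtual class \cite{Pk}, built from Kuranishi structures on exploded manifolds. Farajzadeh-Tehrani \cite{FT1,FT2} proved compactness and transversality for log maps and treated certain semi-positive pairs, deferring the general case to a future gluing theorem. Theorem~\ref{main} gives invariants of all pairs from his log maps without one.

The main new step is Theorem~\ref{stab}, which produces a class $\theta$ of fiber integral $1$ supported where the domain is fine. It is a cohomological substitute for marking the intersections with a Donaldson divisor. Because $\theta$ does not constrain the perturbations, no correction terms arise. The use of \v Cech continuity and of boundary strata of codimension two is taken from \cite{IP1,IP2}.

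Some things are not proved here. We do not compute the difference in Theorem~\ref{div} for $g\ge2$, nor show that it vanishes in the range \eqref{old}. We do not identify our class with those defined by other methods; for $V=\emptyset$, Theorem~\ref{main} reduces that problem to verifying A1--A3. Finally, our relative spaces are not the expanded ones used in \cite{IP1}, and we do not allow a branch of $V$ to cross itself.

\section{Families of curves}\label{S2}

From now on $H^*$ denotes rational \v Cech cohomology. For compact metrizable $K$ we identify $\check H_d(K;\Q)$ with the dual of $H^d(K)$. For $O\subset K$ open we have $H_c^*(O)=H^*(K,K\setminus O)$, and we use the same letter for a class and its extension by zero. We need three standard facts \cite{Br,En}.

\begin{itemize}
\item[(T1)] If $E\to B$ is a proper map of metrizable spaces and $Z\subset E$ is closed, then $H^*(E_b,Z_b)$ is the direct limit of $H^*(E_W,Z_W)$ over the neighborhoods $W$ of $b$.
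\item[(T2)] For separable metrizable spaces, a countable union of compact sets of dimension $\le r$ has dimension $\le r$, and a map of compact spaces with fibers of dimension $\le r$ lowers dimension by at most $r$. If $O$ is open in a locally compact space $U$ and $\dim(U\setminus O)\le r$, then $H_c^j(O)\to H^j_c(U)$ is onto for $j>r$ and bijective for $j>r+1$.
\item[(T3)] If a finite group $\Gamma$ acts on a compact metrizable space $K$, then $H^*(K/\Gamma)=H^*(K)^\Gamma$.
\end{itemize}

Let $C$ be a connected nodal marked curve, not necessarily stable. Let $C[\ell]$ be the space of ways of adding $\ell$ ordered points to $C$, where a rational component is inserted whenever a new point meets a special point \cite{Kn}. Thus $C[1]=C$, and $C[\ell+1]\to C[\ell]$ is a family of nodal curves. By induction, $C[\ell]$ is a reduced projective variety of pure dimension $\ell$, in which the configurations of distinct non-special points are open and dense. Its irreducible components $F_{\mathbf v}$ are indexed by the sequences $\mathbf v=(v_1,\dots,v_\ell)$ that record which component $C_v$ carries each point. A holomorphic family $\cC\to S$ of nodal marked curves gives a proper flat family $\cC[\ell]\to S$.

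\begin{defn}
A map $\pi:E\to B$ of compact metrizable spaces is a \emph{configuration family} of rank $\ell$ if each fiber is presented as a quotient $\iota_b:C_b[\ell]\to E_b$ by a finite group of automorphisms of a nodal marked curve $C_b$, and the following holds. Whenever $b_k\to b$, the curves $C_{b_k}$ converge to $C_b$ as fibers of a holomorphic family $\cC$ over a polydisk, and the maps $\iota_{b_k}$ converge uniformly to $\iota_b$ along the fibers of $\cC[\ell]$.
\end{defn}

\begin{lemma}\label{int}
A configuration family has integration maps $\pi_!:H_c^{j+2\ell}(\pi^{-1}O)\to H_c^j(O)$, for $O\subset B$ open, that commute with extension by zero and have the following properties.
\begin{enumerate}[(a)]
\item Over a point, $\pi_!$ is integration over $C_b[\ell]$. For a bundle of compact complex manifolds it is the usual fiber integral.
\item $\pi_!(\alpha\cup\pi^*\xi)=\pi_!\alpha\cup\xi$.
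\item Let $\tilde h:E'\to E$ be a map of configuration families of rank $\ell$ covering $h:B'\to B$. Suppose that on each fiber it is induced by a map $C'\to C$ that forgets marked points and contracts rational components. Then $\pi'_!\tilde h^*=h^*\pi_!$.
\item If a composition $\pi\pi'$ of configuration families is a configuration family modelled on $C_b[\ell+\ell']\to C_b[\ell]$, then $(\pi\pi')_!=\pi_!\pi'_!$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (T1), the sheaf $R^j\pi_*\Q$ has stalks $H^j(E_b)$, so it vanishes for $j>2\ell$. Let $\alpha$ be a class of degree $2\ell$ defined near $E_b$, and let $b_k\to b$. By (T1) again, for large $k$ the classes $\iota_{b_k}^*\alpha$ and $\iota_b^*\alpha$ are restrictions of one class defined near $C_b[\ell]$ in $\cC[\ell]$. The fundamental cycles of the fibers of this flat family are homologous, so these classes have the same integral. Integration therefore defines a map of sheaves $R^{2\ell}\pi_*\Q\to\Q$. We get a morphism
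\[
R\pi_*\Q\longrightarrow R^{2\ell}\pi_*\Q[-2\ell]\longrightarrow\Q[-2\ell]
\]
in the derived category, and define $\pi_!$ by applying $H_c^*(O;\,\cdot\,)$. This gives (a) and (b).

A morphism to $\Q[-2\ell]$ from a complex with no cohomology above degree $2\ell$ is determined by its effect on stalks in degree $2\ell$. So (c) and (d) can be checked on top degree classes of a single fiber. For (c), the map $C'[\ell]\to C[\ell]$ preserves fundamental cycles: each component of $C[\ell]$ is the birational image of one component of $C'[\ell]$, and the other components drop dimension. For (d), the top cohomology of $C_b[\ell+\ell']$ is spanned by classes supported in small balls of distinct non-special points, and for these the claim is Fubini's theorem.
\end{proof}

\section{Moduli spaces of holomorphic maps}\label{S3}

\subsection{Adapted structures and perturbations}

\begin{defn}
An \emph{adapted structure} on $(X,V)$ consists of a symplectic form $\omega$, an almost complex structure $J$ that it tames and, for each $i$, a complex line bundle $L_i$ with a connection $\nabla$ and a section $\sigma_i$ with zero set $V_i$. We require that $\nabla\sigma_i:TX\to L_i$ be complex linear everywhere, and that at each point $x$ the covectors $\nabla\sigma_i$ with $x\in V_i$ be linearly independent.
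\end{defn}

For $V=\emptyset$ this is just a tame pair. A simple normal crossing divisor in a K\"ahler manifold gives an example, and Lemma~\ref{adapt} gives the general case. The \emph{log tangent bundle}
\[
T=\{(\xi,\lambda)\in TX\oplus\cx^N : \nabla_\xi\sigma_i=\lambda_i\sigma_i\text{ for all }i\}
\]
is the kernel of a complex linear surjection onto $\bigoplus L_i$. It has the same rank as $TX$, and $c_1(T)=c_1(X)-\sum c_1(L_i)$.

For $2g-2+n>0$, let $\oU=\oU_{g,n}$ be the universal curve, regarded as a complex orbifold. Let $\cV$ be the Fr\'echet space of smooth orbifold sections $\nu=(\nu^X,\lambda_1,\dots,\lambda_N)$ of $\Lambda^{0,1}T^*\oU\otimes_\cx T$ over $\oU\times X$. In the unstable range let $\oU$ be a point and $\cV=0$. A parameter $p$ is an adapted structure together with some $\nu\in\cV$. Perturbations pull back along the maps $\oU_{g,n+\ell}\to\oU_{g,n}$.

A map $f:C\to X$ from a nodal marked curve has a graph $F=(\iota,f):C\to\oU\times X$, where $\iota$ is the stabilization. We consider the solutions of
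\begin{equation}\label{CR}
\del_Jf=F^*\nu^X
\end{equation}
that represent $A$ and have finite automorphism group. Their graphs are holomorphic for an almost complex structure $J_\nu$ on $\oU\times X$. The following facts about the space of isomorphism classes of solutions are standard; see \cite{RT}, \cite{MS} and \cite[\S4 and Appendix]{IP1}.

\begin{itemize}
\item[(G1)] Over a family of parameters with the $C^\infty$ topology, the moduli space is metrizable and proper. Over a compact family, the components of the maps represent finitely many homology classes.
\item[(G2)] If $f_k\to f$, the domains converge as fibers of a holomorphic family in which each node has a neighborhood $\{xy=\tau\}$. The graphs converge uniformly, and in $C^\infty$ away from the nodes. On the necks, $|dF_k|\le\mathrm{const}\,(|x|^\delta+|y|^\delta)$ in the cylindrical metric, for some $0<\delta<1$ (cf.\ \cite[Lemma~4.7.3]{MS}).
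\item[(G3)] If the perturbation is pulled back, the map that forgets $\ell$ points is continuous, with fibers $C[\ell]/\Aut f$. Over a compact family of parameters it is a configuration family.
\item[(G4)] The cotangent lines at the marked points form orbifold line bundles. They have rational Chern classes $\psi_j\in H^2$.
\end{itemize}

\subsection{Relative moduli spaces}

If $f$ solves \eqref{CR}, give $f^*L_i$ the holomorphic structure $\nabla^{0,1}-F^*\lambda_i$. Since $\nabla\sigma_i$ is complex linear and $\nu$ takes values in $T$, the section $\sigma_i\circ f$ is holomorphic. Write $C_v$ for the components of the normalization of $C$, and put $I_v=\{i: f(C_v)\subset V_i\}$.

Consider non-zero meromorphic sections $\zeta_{vi}$ of $f^*L_i$ over $C_v$ such that
\begin{itemize}
\item[(L1)] $\zeta_{vi}=\sigma_i\circ f$ for $i\notin I_v$;
\item[(L2)] the sections $\zeta_{vi}$ have order $s_{ji}$ at the $j$th marked point, opposite orders on the two branches of each node, and no other zeros or poles.
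\end{itemize}
Let $\mathsf E$ be the set of nodes. For $e\in\mathsf E$, choose coordinates $x$ and $y$ on its two branches, which lie in $C_v$ and $C_{v'}$, say. Then
\[
\zeta_{vi}=x^{m_{ei}}(\kappa+o(1)),\qquad \zeta_{v'i}=y^{-m_{ei}}(\kappa'+o(1))
\]
for non-zero vectors $\kappa,\kappa'$ in one fiber of $L_i$. Set $c_{ei}=\kappa'/\kappa\in\cx^*$. Let $G=\prod_v(\cx^*)^{I_v}$ and define
\[
\rho:(\cx^*)^{\mathsf E}\times G\to(\cx^*)^{\mathsf E\times N},\qquad \rho(\tau,t)_{ei}=\tau_e^{m_{ei}}\,t_{vi}/t_{v'i},
\]
with the convention that $t_{vi}=1$ for $i\notin I_v$. The last condition is:
\begin{itemize}
\item[(L3)] there is a sequence in $(\cx^*)^{\mathsf E}\times G$, all of whose coordinates tend to $0$, whose image under $\rho$ tends to $c$.
\end{itemize}
It does not depend on the choice of $x$ and $y$, or on the scaling of the $\zeta_{vi}$ with $i\in I_v$.

\begin{defn}
A \emph{log structure} on $f$ is a collection $\zeta$ satisfying (L1)--(L3). The space $\oM^p=\oM^p_{A,g,n,s}(X,V)$ consists of the stable solutions of \eqref{CR} that admit a log structure. Its \emph{main stratum} consists of the maps with smooth domain and image not contained in $V$.
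\end{defn}

\begin{lemma}\label{trop}
For a log structure, $c\in\im\rho$. Moreover, there are numbers $l_e>0$ and $h_{vi}\ge0$, with $h_{vi}>0$ exactly when $i\in I_v$, such that $h_{v'i}-h_{vi}=m_{ei}l_e$. In particular, $\dim_\cx\ker\rho\ge1$ off the main stratum.
\end{lemma}

\begin{proof}
The image of a homomorphism of algebraic tori is closed. Apply $-\log|\cdot|$ to the sequence in (L3). All entries tend to $+\infty$, while the distance to the kernel of the linear map induced by $\rho$ stays bounded. Hence that kernel contains a vector with positive entries.
\end{proof}

Conversely, the conclusions of Lemma~\ref{trop} imply (L3), and they are the last two conditions in the definition of a log map in \cite{FT1}. So, for the structures considered there, $\oM^p$ is the image of the log moduli space in the space of stable maps. That map is a local embedding, and an embedding in genus $0$. The next theorem is a version for families of the compactness theorem of \cite{FT1,FT2}.

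\begin{theorem}\label{closed}
If $p_k\to p$ and a sequence $f_k\in\oM^{p_k}$ converges to a stable map $f$, then $f\in\oM^p$.
\end{theorem}

The proof is in the appendix. Thus (G1) holds for the relative spaces. So does (G3), by the following lemma.

\begin{lemma}\label{forget}
Let $\tilde f$ be a stable map with one extra marked point, of contact order zero, for a pulled-back perturbation. Then $\tilde f$ admits a log structure if and only if its image $f$ under the forgetful map does.
\end{lemma}

\begin{proof}
If no component is contracted, the two conditions are identical. Such $\tilde f$ are dense in the fiber over $f$, so one implication follows from Theorem~\ref{closed}.

Now suppose that $\tilde f$ has a log structure and a sphere is contracted. On this sphere the map is constant and the perturbation vanishes. Each $\zeta_i$ is a monomial there, with zeros and poles only at the two other special points. So the remaining sections satisfy (L1) and (L2) for $f$. If the sphere carries one node, (L3) follows by dropping coordinates. If it carries two nodes $e_1,e_2$ that become a node $e$, use reciprocal coordinates at them. Then $c_{ei}=c_{e_1i}c_{e_2i}$, and (L3) holds with $\tau_e=\tau_{e_1}\tau_{e_2}$.
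\end{proof}

\section{Integration over the domain-fine locus}\label{S4}

Let $U^p\subset\oM^p$ be the set of maps with fine domain, and $U^{p,\circ}$ its intersection with the main stratum. Both are open, also in families of parameters. Adding marked points to a fine curve gives a fine curve, so $\pi^{-1}(U^p)\subset U_\ell^p$.

\subsection{The strata}\label{strata}

The dimension formula below is that of \cite{FT2}. We derive it by working relative to the data of line bundles with sections, an idea from algebraic log geometry (cf.\ \cite{AW}).

Let $C$ be a fine curve with holomorphic line bundles $\cL_i$ and holomorphic sections $u_i$. Put
\[
E=\big\{(z,x,\Phi): z\in C,\ x\in X,\ \Phi_i:(\cL_i)_z\xrightarrow{\ \cong\ }(L_i)_x,\ \Phi_i(u_i(z))=\sigma_i(x)\big\}.
\]
The derivative of the defining equation in $(x,\Phi)$ is the surjection whose kernel is $T$. So over each $C_v$ the projection $E\to C_v$ is a submersion with vertical tangent bundle $T$. For a section $(f,\Phi)$ of $E$, apply $\nabla^{0,1}$ to $\Phi_i(u_i)=\sigma_i\circ f$. This shows that the left side of
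\begin{equation}\label{logCR}
\big(\del_Jf,\ \Phi_i^{-1}\nabla^{0,1}\Phi_i\big)=F^*\nu
\end{equation}
takes values in $f^*T$. Equation \eqref{logCR} says that $f$ solves \eqref{CR} and that each $\Phi_i:\cL_i\to f^*L_i$ is holomorphic. It is the equation for pseudo-holomorphic sections of $E$, so the usual Fredholm theory applies. Its linearization, on $W^{1,q}$ sections ($q>2$) that are continuous at the nodes, is a real Cauchy-Riemann operator
\[
D_f:W^{1,q}(f^*T)\to L^q(\Lambda^{0,1}\otimes f^*T)
\]
of index $2c_1(T)A+(1-g)\dim_\R X$.

The \emph{type} of a log structure consists of the marked dual graph, the homology classes of the components, the sets $I_v$ and the orders $m_{ei}$. There are countably many types. Fix one, and a small ball $B$ of fine curves with that dual graph, with holomorphically varying coordinates at the nodes. For $(b,c)\in B\times\im\rho$ define $\cL_i$ on $C_b$ as follows. On $C_v$ it is the line bundle of the divisor prescribed by (L2), with its canonical meromorphic section $1_{vi}$. These are glued so that the leading coefficients of the $1_{vi}$ have ratios $c_{ei}$.

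Let $u_i$ be $1_{vi}$ on $C_v$ if $i\notin I_v$, and $0$ otherwise. This is a holomorphic section on $C_b$. Indeed, by Lemma~\ref{trop} we have $m_{ei}=0$ and $c_{ei}=1$ if $i\notin I_v\cup I_{v'}$, and $m_{ei}>0$ if $i\in I_{v'}\setminus I_v$. The formula $\zeta_{vi}=\Phi_i(1_{vi})$ turns log structures of the given type into solutions $(b,c,f,\Phi)$ of \eqref{logCR}.

Call a solution \emph{regular} if the linearization in all the variables $(b,c,f,\Phi)$ is onto. The group $G$ acts freely on solutions by rescaling the $\zeta_{vi}$, and the orbit is determined by $f$ and the type. So, near a regular solution, a slice to this action maps continuously and injectively to the space of stable maps. We have
\[
\dim_\cx B=3g-3+n-|\mathsf E|,\qquad \dim_\cx\im\rho=|\mathsf E|+\dim_\cx G-\dim_\cx\ker\rho .
\]
Hence the slice is a manifold of real dimension
\begin{equation}\label{stratdim}
d-2\dim_\cx\ker\rho .
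\end{equation}
On the main stratum $\rho$ is trivial. The regular points of $U^{p,\circ}$ form an open subset $U^{p,reg}$, which is a $d$-manifold. It is oriented by the complex orientation of $B$ and by deforming $D_f$ to its complex linear part \cite{MS}. This is the open set in Axiom A1.

Call $p$ \emph{generic} if all solutions of all types are regular. Call a path \emph{generic} if its endpoints are generic and the linearizations that include the path variable are all onto. Given a smooth path of adapted structures, trivialize the bundles $T$ along it, so that the parameters over it form the convex set $\mathcal P=[0,1]\times\cV$.

\begin{lemma}\label{generic}
Generic parameters are dense in each $\{t\}\times\cV$. Two generic parameters in a convex open subset of $\mathcal P$ are joined by a generic path in that subset.
\end{lemma}

\begin{proof}
A fine curve embeds in the manifold part of $\oU$. So variations of $\nu$ produce all smooth $f^*T$-valued $(0,1)$-forms supported away from the nodes. These are dense in $L^q$, and the image of $D_f$ is closed and of finite codimension. Thus the linearization including $\nu$ is onto. Now apply the Sard-Smale theorem to each type and to countably many balls $B$, passing from $C^k$ to $C^\infty$ perturbations as in \cite[Chapter 3]{MS}.
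\end{proof}

\subsection{The integral}

The next proposition is a compactly supported version of the construction in \cite[\S5]{IP1} and \cite{IP2}.

\begin{prop}\label{RT}
There is a unique collection of linear maps $\int_{U^p}:H_c^d(U^p)\to\Q$ such that:
\begin{enumerate}[(a)]
\item on $H_c^d(U^{p,reg})$, it is integration over this oriented manifold;
\item for each smooth path $\gamma$ and each $\alpha\in H_c^d(U^\gamma)$, the number $\int_{U^{\gamma(t)}}\alpha$ is independent of $t$.
\end{enumerate}
\end{prop}

\begin{proof}
If $p$ is generic, then $U^p\setminus U^{p,\circ}$ has dimension at most $d-2$, by \eqref{stratdim}, Lemma~\ref{trop} and (T2). So $H_c^d(U^{p,\circ})\cong H^d_c(U^p)$, and (a) defines the integral. If $\gamma$ is generic, then $U^{\gamma,\circ}$ is an oriented cobordism whose complement in $U^\gamma$ has dimension at most $d-1$. Each $\alpha\in H_c^d(U^\gamma)$ then comes from $H_c^d(U^{\gamma,\circ})$, so it has the same integral at the two ends.

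Now let $p\in\mathcal P$ be arbitrary and $\alpha\in H_c^d(U^p)$. Apply (T1) to the pair formed by the moduli space and the complement of its domain-fine locus. It shows that $\alpha$ extends to a class $\tilde\alpha$ over a convex neighborhood $W$ of $p$, and that any two extensions agree over a smaller neighborhood. By Lemma~\ref{generic} and the previous paragraph, $\int_{U^{p'}}\tilde\alpha$ is the same for all generic $p'\in W$. Define $\int_{U^p}\alpha$ to be this number.

We may take $p'$ with the same adapted structure as $p$, so the definition does not depend on $\mathcal P$. It is forced by (a) and by (b) for the segment from $p$ to $p'$, which proves uniqueness. By construction $\int_{U^{p'}}\tilde\alpha$ is constant for all $p'\in W$. For $\alpha$ as in (b), (T1) shows that $\alpha$ agrees near each $t$ with the pullback of such an extension. So the integral is locally constant in $t$, proving (b).

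Finally, let $f\in U^{p,reg}$. By the implicit function theorem, $f$ has a neighborhood $\R^d\times W$ in the moduli space over a small $W$, consisting of regular points. A generator of $H_c^d(\R^d)$ extends over $W$ as a product, so its integral at $p$ equals its integral at a nearby generic parameter. Such classes span $H_c^d(U^{p,reg})$, which proves (a).
\end{proof}

By uniqueness, the integral is unchanged by relabelling the marked points.

\begin{lemma}\label{fubini}
For $\alpha\in H_c^{d+2\ell}(\pi^{-1}U^p)$ we have $\int_{U_\ell^p}\alpha=\int_{U^p}\pi_!\alpha$.
\end{lemma}

\begin{proof}
Extend $\alpha$ over a short segment from $p$ to a generic parameter. Both sides are constant along the segment, by Proposition~\ref{RT}(b) and Lemma~\ref{int}(c). So we may assume that $p$ is generic for $\oM^p$.

Let $O\subset\pi^{-1}(U^{p,\circ})$ be the set of maps with smooth domain. It is a bundle over $U^{p,\circ}$ whose fibers are spaces of $\ell$ distinct unmarked points. The equation does not involve these points, so $O$ consists of regular maps and has the product orientation. The complement of $O$ in $\pi^{-1}U^p$ has fibers of dimension $2\ell-2$ over $U^{p,\circ}$, and fibers of dimension $2\ell$ over a set of dimension at most $d-2$. By (T2), $\alpha$ comes from $H_c^{d+2\ell}(O)$. By Proposition~\ref{RT}(a) and Fubini's theorem, both sides equal its integral over $O$.
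\end{proof}

\section{Stabilizing classes}\label{S5}

In this section $\oM$ is the moduli space over one parameter, or over a smooth path along which a single symplectic form $\omega$ tames every $J$. Let $Z_\ell=\oM_\ell\setminus U_\ell$.

\begin{defn}
A \emph{stabilizing class} for $\oM$ is a class $\theta\in H_c^{2\ell}(U_\ell)$, for some $\ell$, whose image in $H^{2\ell}(\oM_\ell)$ satisfies $\pi_!\theta=1$.
\end{defn}

We start with the familiar relatively ample class on the universal curve (cf.\ \cite{BM,Si,HS}).

\begin{lemma}\label{ample}
There are a class $a\in H^2(\oM_1)$ and an integer $r$ such that, on the domain $C$ of each $f\in\oM$, the degrees $a_v$ of $a$ on the components are integers with $a_v\ge3$ and $\sum_va_v=r$.
\end{lemma}

\begin{proof}
By (G1), the components represent finitely many classes $A_v$. Approximating and scaling $[\omega]$, choose $w\in H^2(X;\Z)$ with $w(A_v)\ge9$ whenever $\omega(A_v)>0$. Set
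\[
a=3\psi_{n+1}+\mathrm{ev}_{n+1}^*w+R\,\mathrm{st}^*\psi_{n+1},
\]
where $\mathrm{st}:\oM_1\to\oM_{g,n+1}$ is stabilization and $R$ is a large integer. The last term is omitted if $2g-2+n\le0$.

The degree of $\psi_{n+1}$ on $C_v$ is $2g_v-2+n_v\ge-2$, where $n_v$ is the number of special points. Suppose that $\iota$ is constant on $C_v$. Then the last term has degree $0$, and $f$ is $J$-holomorphic on $C_v$. If $f$ is constant there, stability gives $a_v\ge3$. If not, $\omega(A_v)>0$ and $a_v\ge-6+9=3$. On the other components $\mathrm{st}^*\psi_{n+1}$ has degree at least $1$ and the first two terms are bounded below, so $a_v\ge3$ for large $R$. The total degree depends only on $(A,g,n)$.
\end{proof}

For $1\le j\le r$, let $\varpi_j:\oM_j\to\oM_1$ forget all the extra points except the $j$th. Define
\begin{equation}\label{eta}
\eta_j=\varpi_j^*(a+\psi_{n+1})-\psi_{n+j}\in H^2(\oM_j),\qquad
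\eta=\frac1{r!}\,\eta_1\cup\dots\cup\eta_r\in H^{2r}(\oM_r),
\end{equation}
where each $\eta_j$ is pulled back to $\oM_r$ by forgetting the last $r-j$ points.

\begin{lemma}\label{urn}
We have $\pi_!\eta=1$. For each $f\in\oM$, the restriction of $\eta$ to $Z_r\cap\pi^{-1}(f)$ is zero.
\end{lemma}

\begin{proof}
Let $C$ be the domain of $f$. The fiber of $C[j]\to C[j-1]$ over distinct non-special points $y_1,\dots,y_{j-1}$ is a copy of $C$. On it, $\psi_{n+j}-\varpi_j^*\psi_{n+1}$ is the class of $y_1+\dots+y_{j-1}$. So the degree of $\eta_j$ on $C_v$ is $a_v$ minus the number of these points that lie on $C_v$.

The map $F_{v_1,\dots,v_j}\to F_{v_1,\dots,v_{j-1}}$ is a surjection of irreducible varieties with general fiber $C_{v_j}$. Pushing forward one step at a time gives
\[
\int_{F_{\mathbf v}}\eta=\frac1{r!}\prod_va_v(a_v-1)\cdots(a_v-k_v+1),
\]
where $k_v$ is the number of times that $v$ occurs in $\mathbf v$. The product vanishes if some $k_v>a_v$. Since $\sum k_v=r=\sum a_v$, it therefore vanishes unless $k_v=a_v$ for every $v$. There are $r!/\prod a_v!$ such sequences, and each contributes $\prod a_v!/r!$. Hence $\pi_!\eta=1$.

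Let $Z\subset C[r]$ be the closed algebraic set of configurations whose marked curve is not fine. A curve with at least three general marked points on each component is fine. So $Z$ contains no $F_{\mathbf v}$ with $k_v=a_v$ for all $v$. Thus $\eta$ integrates to zero over every $r$-dimensional irreducible component of $Z$. These integrals detect $H^{2r}(Z)$, so $\eta|_Z=0$. Finally, $Z_r\cap\pi^{-1}(f)=Z/\Aut f$, and (T3) applies.
\end{proof}

To pass from vanishing on each fiber to global vanishing, we use the cup product argument of Lusternik-Schnirelmann theory. Divide $kr$ extra points into $k$ blocks of size $r$, and let $\pr_j:\oM_{kr}\to\oM_r$ remember the $j$th block.

\begin{theorem}\label{stab}
For some $k$, the class $\pr_1^*\eta\cup\dots\cup\pr_k^*\eta$ lifts to a stabilizing class $\theta\in H_c^{2kr}(U_{kr})$.
\end{theorem}

\begin{proof}
By Lemma~\ref{urn} and (T1), each $f\in\oM$ has a closed neighborhood $K$ such that $\eta$ vanishes on $Z_r\cap\pi^{-1}K$. Cover $\oM$ by finitely many such sets $K_1,\dots,K_k$, and put
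\[
O_j=\oM_r\setminus(Z_r\cap\pi^{-1}K_j).
\]
Then $\eta$ lifts to a class $\tilde\eta_j\in H_c^{2r}(O_j)$. The product $\theta$ of the classes $\pr_j^*\tilde\eta_j$ lies in $H_c^{2kr}(O)$, where $O=\bigcap_j\pr_j^{-1}O_j$.

A point of $O$ lies over some $K_j$, so its image under that $\pr_j$ has fine domain. Then the point itself has fine domain. Hence $O\subset U_{kr}$. Integrating out one block at a time with Lemma~\ref{int}(b)--(d) gives $\pi_!\theta=(\pi_!\eta)^k=1$.
\end{proof}

\begin{rem}
Here is the motivation for \eqref{eta}. Suppose that $a$ is the Chern class of a holomorphic line bundle $\cL$ on the universal curve. Then $r!\,\eta$ is the classical expression for the Euler class of the bundle with fibers $H^0(\cL|_{y_1+\dots+y_r})$. So $\eta$ represents the condition that the extra points be the zeros of a section of $\cL$. A Donaldson divisor supplies such a section, but the section may vanish on whole components. The Euler class requires no section.
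\end{rem}

\section{Defining the VFC via stabilizing classes}\label{S6}

Fix a parameter and omit it from the notation. Choose a stabilizing class $\theta\in H_c^{2\ell}(U_\ell)$ and \emph{define} $[\oM]\vir$ by \eqref{formula}. The next lemma is the analog of comparing two Donaldson divisors by using both at once \cite{CM,IP1}.

\begin{lemma}\label{key}
For every $\ell'\ge0$ and $\alpha\in H_c^{d+2\ell'}(U_{\ell'})$,
\[
\int_{U_{\ell'}}\alpha=\langle[\oM]\vir,\pi_!\alpha\rangle .
\]
In particular, $[\oM]\vir$ does not depend on $\theta$ or $\ell$.
\end{lemma}

\begin{proof}
Let $\pr:\oM_{\ell+\ell'}\to\oM_\ell$ and $\pr':\oM_{\ell+\ell'}\to\oM_{\ell'}$ remember the two blocks of points. The class $\beta=\pr^*\theta\cup\pr'^*\alpha$ is compactly supported in $\pr^{-1}U_\ell\cap\pr'^{-1}U_{\ell'}$. So Lemma~\ref{fubini} applies to both maps, and
\[
\int_{U_{\ell'}}\pr'_!\beta=\int_{U_{\ell+\ell'}}\beta=\int_{U_\ell}\pr_!\beta .
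\]
By Lemma~\ref{int}(b) and (c), we have $\pr'_!\beta=\pi^*(\pi_!\theta)\cup\alpha=\alpha$ and $\pr_!\beta=\theta\cup\pi^*(\pi_!\alpha)$. This proves the formula. For the last statement, take $\alpha=\theta'\cup\pi^*\xi$, where $\theta'$ is another stabilizing class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first verify the axioms. Lemma~\ref{key} with $\ell'=0$ says that $[\oM]\vir$ restricts to $\int_U$ on $H_c^d(U)$. So A1 follows from Proposition~\ref{RT}(a).

For A2, subdivide the path so that on each piece one symplectic form tames every $J$. Theorem~\ref{stab} gives a stabilizing class over such a piece. It restricts to a stabilizing class at each parameter, and Proposition~\ref{RT}(b) shows that \eqref{formula} is constant along the piece.

For A3, let $\theta'\in H_c^{2\ell}(U_{1+\ell})$ be a stabilizing class for $\oM_1$, and let $\pi':\oM_{1+\ell}\to\oM_1$ be the forgetful map. By Lemmas~\ref{key} and \ref{int},
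\[
\langle[\oM_1]\vir,\xi\rangle=\int_{U_{1+\ell}}\theta'\cup\pi'^*\xi
=\big\langle[\oM]\vir,\pi_!\pi'_!(\theta'\cup\pi'^*\xi)\big\rangle
=\langle[\oM]\vir,\pi_!\xi\rangle .
\]

Now let $\mu$ be any assignment satisfying A1--A3. Its restrictions to the groups $H_c^d(U^p)$ satisfy (a) and (b) of Proposition~\ref{RT}, so they are the integrals $\int_{U^p}$. Applying A3 $\ell$ times gives
\[
\langle\mu(\oM),\xi\rangle=\langle\mu(\oM),\pi_!(\theta\cup\pi^*\xi)\rangle
=\langle\mu(\oM_\ell),\theta\cup\pi^*\xi\rangle=\int_{U_\ell}\theta\cup\pi^*\xi .
\]
Thus $\mu(\oM)=[\oM]\vir$. The description of $\theta$ is given by \eqref{eta} and Theorem~\ref{stab}.
\end{proof}

The uniqueness argument uses A2 only for paths along which $J$ is fixed and $\nu$ varies.

Next let $f$ be any point of the main stratum, with automorphism group $\Gamma$. Call $f$ regular if the linearization of \eqref{logCR}, including variations of the marked domain, is onto. The implicit function theorem then gives a neighborhood $W/\Gamma$ of $f$, where $W$ is an oriented $d$-manifold carrying a $\Gamma$-equivariant family of regular maps with smooth domains $\cC\to W$.

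\begin{prop}\label{orb}
For $\xi\in H_c^d(W/\Gamma)$ we have $\langle[\oM]\vir,\xi\rangle=\frac1{|\Gamma|}\int_W\xi$.
\end{prop}

\begin{proof}
We have $\pi^{-1}(W/\Gamma)=\cC[\ell]/\Gamma$. Let $O\subset\cC[\ell]$ be the set of configurations whose marked curve is smooth and fine. Then $\Gamma$ acts freely on $O$, and $O/\Gamma\subset U_\ell^{reg}$. The rest of $U_\ell\cap\pi^{-1}(W/\Gamma)$ consists of maps with singular domain and has codimension at least $2$. So $\theta\cup\pi^*\xi$ comes from $H_c^{d+2\ell}(O/\Gamma)$. By Proposition~\ref{RT}(a), its integral is $|\Gamma|^{-1}\int_{\cC[\ell]}\theta\cup\pi^*\xi=|\Gamma|^{-1}\int_W\xi$.
\end{proof}

\section{Relation to stabilizing divisors}\label{S7}

This section proves Theorem~\ref{div}; the dimension count is modelled on \cite{TZ}. Let $(L_0,\sigma_0)$ define $D$, and let $T'$ be the log tangent bundle of $V\cup D$. A perturbation for $(X,V\cup D)$ with $n$ marked points gives one for $\oM$ by dropping $\lambda_0$, and one for $\oM'$ by pullback. For all of these, $\phi$ is defined by dropping the sections $\zeta_{v0}$ and applying Lemma~\ref{forget}. The set $Y$ is closed in this family of moduli spaces. We must show that
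\begin{equation}\label{goal}
\langle[\oM']\vir,\phi^*\xi\rangle=k!\,\langle[\oM]\vir,\xi\rangle\qquad\text{for all }\xi\in H_c^d(\oM\setminus Y).
\end{equation}

\medskip\noindent{\sc Step 1.} Replace $n$ by $n+\ell$ and $\xi$ by $\theta\cup\pi^*\xi$. By A3 and Lemma~\ref{int}, neither side of \eqref{goal} changes. So we may assume that $\xi\in H_c^d(U\setminus Y)$. By (T1) and A2, we may also replace $\nu=0$ by any small perturbation for $(X,V\cup D)$. For small $\nu$, Gromov compactness and the hypothesis on $D$ show that $f^*L_0$ has degree zero on each component mapped into $D$, and that $f(C)\not\subset D$.

\medskip\noindent{\sc Step 2.} For $f\in U\setminus Y$, let $C'$ be the union of the components mapped into $D$. Its connected components have arithmetic genera $g'_j\le1$. Refine the types of Section~\ref{strata} by recording $C'$ and the multiplicities of the zeros of $\sigma_0\circ f$ on the other components, at special and at non-special points. These multiplicities add up to $k$.

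Apply the description in Section~\ref{strata} to $V\cup D$, letting $(\cL_0,u_0)$ range over all pairs of the refined type. The index of $D_f$ drops by $2k$. The pair is specified by the positions of its $k'$ non-special zeros, a point of $\mathrm{Pic}^0(C_v)$ for each $C_v\subset C'$, and a gluing constant at each of the $k''$ nodes mapped to $D$. Rescaling $\Phi_0$ on each $C_v\subset C'$ acts freely on solutions. As in Lemma~\ref{generic}, all solutions are regular for a dense set of $\nu$. For such $\nu$ the stratum has dimension
\[
d-2\dim_\cx\ker\rho-2\Big(k-k'-k''-\sum_{C_v\subset C'}(g_v-1)\Big).
\]
The nodes with both branches in $C'$, together with the last sum, contribute $-\sum(g'_j-1)\ge0$ to the bracket. Every other node mapped to $D$ uses at least one of the $k$ zeros. So the bracket is non-negative, and strata outside the main stratum have dimension at most $d-2$. On the main stratum the bracket is $k-k'$. This is positive except on the open set $\mathcal N$ of maps for which $\sigma_0\circ f$ has $k$ simple zeros at unmarked points. By (T2), $\xi$ comes from $H_c^d(\mathcal N)$.

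\medskip\noindent{\sc Step 3.} Let $f'\in\phi^{-1}(\mathcal N)$. By (L2), a tree of spheres contracted by $\phi$ would carry at most one marked point, contradicting stability. So $f'$ is a map $f\in\mathcal N$ with an ordering of its $k$ zeros. Thus $\phi^{-1}(\mathcal N)\to\mathcal N$ is a $k!$-sheeted cover, and it consists of regular maps by Step 2. By A1, it remains to show that $\mathcal N$ consists of regular maps for $(X,V)$ and that the cover preserves orientations.

The operators $D_f$ on $f^*T$ and $D'_f$ on $f^*T'$ satisfy $D_f\jmath=\jmath D'_f$, where $\jmath:T'\to T$ is the projection. Near a zero of $\sigma_0\circ f$, choose a coordinate $z$ and a holomorphic frame of $f^*L_0$ in which $\sigma_0\circ f=z$. Split $f^*T$ so that the last component of a section $u$ is $w=\nabla_u\sigma_0$. Then $\jmath=\mathrm{diag}(1,\dots,1,z)$. For every smooth map, the $\del$ of $\sigma_0\circ f$ is $\nabla\sigma_0(\del_Jf-F^*\nu^X)$. Linearizing this identity shows that the last component of $D_fu$ is $\del w+z\,Q(u)$ for a smooth bundle map $Q$.

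If $D_fu\in\jmath(L^q)$, it follows that $\del\big((w-w(0))/z\big)\in L^q$. Hence $u$ lies in $\mathcal W=\jmath(W^{1,q})\oplus\cx^k$, where $\cx^k$ is spanned by cut-off sections with $w=1$ near one zero. So the restriction $D_f:\mathcal W\to\jmath(L^q)$ has the same kernel as $D_f$, and its cokernel injects into that of $D_f$. The two indices are equal, so the cokernels agree. The same holds along the linear homotopy from $D_f$ to its complex linear part, so the orientations agree as well.

Finally, moving the $k$ contact points spans $\mathcal W/\jmath(W^{1,q})$ complex linearly, because $\sigma_0\circ f$ is holomorphic with simple zeros. This identifies the linearization for $\oM'$ with the restricted operator, augmented by the variations of the $n$-pointed domain. Regularity and orientations therefore correspond, and \eqref{goal} follows. \qed

\appendix
\section{Limits of log maps and adapted structures}

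\subsection{Proof of Theorem~\ref{closed}}

As in \cite{FT1}, we rescale the sections on each component and compare the scales across the necks. We pass to subsequences freely. Let $\zeta^k$ be a log structure on $f_k:C_k\to X$, and let $C$ be the domain of $f$. By (G2), $C_k$ contains a piece $\{xy=\tau_{e,k}\}$ for each node $e$ of $C$, with $\tau_{e,k}\to0$.

We may assume that each node is either \emph{old}, meaning that $\tau_{e,k}=0$ for all $k$, or \emph{new}, meaning that $\tau_{e,k}\neq0$ for all $k$. Each component $v$ of $C$ then belongs to a component $w(v)$ of $C_k$. We may assume that the sets $I_w$ do not depend on $k$; note that $I_{w(v)}\subset I_v$. In Steps 1--4 we fix $i$ and omit it.

\medskip\noindent{\sc Step 1.} \emph{The orders of $\zeta^k$ at the old nodes are bounded.} Let $h_w$ be the numbers of Lemma~\ref{trop} for $f_k$. For $h\in\R$, add the degrees of $f_k^*L$ on the components with $h_w\le h$. The nodes within this set cancel, the marked points contribute non-negative orders, and each node leaving the set contributes a positive order. The total is bounded by (G1). Every node with non-zero order leaves such a set, so the claim follows. Assume from now on that these orders do not depend on $k$.

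\medskip\noindent{\sc Step 2.} \emph{Convergence away from the special points.} The graph $F_k$ is $J_{\nu_k}$-holomorphic. So the holomorphic structure on $f_k^*L$ is induced by the pullback of a unitary connection on $\oU\times X$, and these connections converge. The graphs have bounded energy, so the curvatures have bounded total mass. By Step 1 and the Poincar\'e-Lelong formula, the Laplacian of $\varphi_k=\log|\zeta^k|$ on each component of $C_k$ is a measure of bounded total mass. Testing it against a truncation of $\varphi_k$ gives
\[
\int_{\{b<\varphi_k<b+R\}}|d\varphi_k|^2\le\mathrm{const}\cdot R\qquad\text{for all }b\in\R,\ R>0 .
\]
Let $K\subset C_v$ be a compact connected domain with smooth boundary and no special points, regarded as a subset of $C_k$. Let $b_k$ be a median of $\varphi_k$ on $K$. Apply the $L^4$ Poincar\'e-Sobolev inequality to $\min\{(\varphi_k-b_k)^\pm,R\}$. It shows that the subset of $K$ where $|\varphi_k-b_k|\ge R$ has area $O(R^{-2})$. So $\varphi_k-b_k$ is bounded in $L^1(K)$. Its Laplacian is uniformly bounded on $K$, so it is locally uniformly bounded in the interior.

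Hence there are constants $t_{v,k}>0$ such that $\zeta^k/t_{v,k}$ converges, smoothly away from the special points of $C_v$, to a holomorphic section $\zeta_v$ without zeros. If $i\notin I_{w(v)}$, then $\zeta^k=\sigma\circ f_k\to\sigma\circ f$. So for $i\notin I_v$ we can take $t_{v,k}=1$, which gives (L1). For $i\in I_v\setminus I_{w(v)}$ we have $t_{v,k}\to0$.

\medskip\noindent{\sc Step 3.} \emph{Frames near the nodes.} Trivialize $L$ near the image of a node. On $\{xy=\tau_{e,k},\ |x|,|y|\le\varepsilon\}$ the holomorphic structure is $\del+\beta_k$, where $|\beta_k|\le\mathrm{const}\,(|x|^\delta+|y|^\delta)$ in the cylindrical metric, by (G2). Write $\beta_k=\beta_k'+\beta_k''$, with the two terms supported where $|x|\ge|y|$ and where $|y|\ge|x|$.

Extended by zero to the $x$-disk, $\beta'_k$ has coefficient $O(|x|^{\delta-1})$. By dominated convergence it converges in $L^q$ for some $q>2$. So the Cauchy transform gives uniformly convergent solutions of $\del g_k'=-\beta_k'$ on the $x$-disk, and similarly $g_k''$ on the $y$-disk. Then $\mathsf f_k=\exp(g_k'(x)+g_k''(y))$ is a holomorphic frame on the neck. These frames converge uniformly to a holomorphic frame $\mathsf f$ on $\{xy=0\}$. The same construction gives convergent frames near the marked points.

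\medskip\noindent{\sc Step 4.} \emph{Convergence at the special points.} At a marked point or a branch of an old node, write $\zeta^k/t_{v,k}=x^mP_k\,\mathsf f_k$, where $P_k$ is holomorphic and has no zeros on the disk. By Step 2 and the maximum principle for $P_k^{\pm1}$, the $P_k$ converge to a function without zeros. So $\zeta_v$ has order $m$, and the leading coefficients converge. If $c_e^k$ and $c_e$ are the ratios for $\zeta^k$ and $\zeta$ at an old node, this gives
\begin{equation}\label{oldnode}
c_e^k\,t_{v,k}/t_{v',k}\to c_e .
\end{equation}

At a new node, $\zeta^k$ has no zeros on the neck. By Step 2 its winding number $m$ is eventually constant. Write
\[
\zeta^k=t_{v,k}\,x^me^{P_k}\,\mathsf f_k=t_{v',k}\,y^{-m}e^{P'_k}\,\mathsf f_k ,
\]
where $P_k$ and $P_k'$ are holomorphic on the neck, $P_k$ converges on $|x|=\varepsilon$, and $P_k'$ converges on $|y|=\varepsilon$. The difference $P'_k-P_k$ is a constant, whose exponential is $\tau_{e,k}^mt_{v,k}/t_{v',k}$. A holomorphic function on an annulus has the same mean on all concentric circles, so this constant converges.

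Thus $P_k$ and $P'_k$ are bounded on both boundary circles, and hence on the neck. Their limits extend over the centers of the two disks, where their values are the limits of the means. So $\zeta_v$ and $\zeta_{v'}$ have orders $m$ and $-m$, which completes the proof of (L2), and
\begin{equation}\label{newnode}
\tau_{e,k}^m\,t_{v,k}/t_{v',k}\to c_e .
\end{equation}

\medskip\noindent{\sc Step 5.} Restore the index $i$. By (L3) for $f_k$, we can choose numbers $\tau'_{e,k}$ for the old nodes and $t'_{wi,k}$ for $i\in I_w$, as small as we like, such that
\[
(\tau'_{e,k})^{m_{ei}}\,t'_{wi,k}\big/\big(t'_{w'i,k}\,c^k_{ei}\big)\to1 .
\]
As usual $t'_{wi,k}=1$ for $i\notin I_w$. Choose them so small that $\tau'_{e,k}\to0$ and $t_{vi,k}\,t'_{w(v)i,k}\to0$ for $i\in I_{w(v)}$. The latter product also tends to $0$ for $i\in I_v\setminus I_{w(v)}$, and it equals $1$ for $i\notin I_v$.

Consider the sequence with coordinates $\tau_{e,k}$ at the new nodes, $\tau'_{e,k}$ at the old nodes, and $t_{vi,k}\,t'_{w(v)i,k}$. Its image under $\rho$ tends to $c$. At old nodes this follows from \eqref{oldnode}. At new nodes it follows from \eqref{newnode}, because $w(v)=w(v')$. Hence (L3) holds for $f$. \qed

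\subsection{Adapting $J$ to the divisor}

\begin{lemma}\label{adapt}
Let $(\omega_t,J_t)$ be a smooth path of tame pairs for which each $V_i$ is $J_t$-holomorphic. After reparametrization, there is a smooth path of adapted structures with the same $\omega_t$ whose almost complex structures are arbitrarily $C^0$-close to $J_t$. If adapted structures extending $J_0$ and $J_1$ are given, the path can be chosen to join them.
\end{lemma}

\begin{proof}
The tautological section on a tubular neighborhood gives $L_i$ and a path of sections $\sigma_i$ with zero set $V_i$, whose normal derivative along $V_i$ is a $J_t$-linear isomorphism. Any two such choices for the same $J$ can be joined. Indeed, identify the line bundles near $V_i$ by matching the derivatives along $V_i$, and away from $V_i$ by matching the sections. The ratio of these identifications tends to $1$ at $V_i$, so they can be patched, and the sections can then be interpolated linearly. We may therefore start and end with the given sections. Choose a path of connections that starts and ends with the given ones.

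An almost complex structure near $J_t$ has $(1,0)$-forms $\alpha+\mu\alpha$ for a small complex linear map $\mu:\Lambda^{1,0}\to\Lambda^{0,1}$. The form $\nabla\sigma_i$ is complex linear for this structure exactly when
\[
\mu\,(\nabla\sigma_i)^{1,0}=(\nabla\sigma_i)^{0,1}.
\]
Near a point $x$, impose these equations for the $i$ with $x\in V_i$. By general position they have a smooth solution of least norm. It vanishes at $x$, and it vanishes identically at the given endpoints. The equations are affine in $\mu$. So a partition of unity gives an arbitrarily small $\mu$ that solves the $i$th equation on a neighborhood of $V_i$, for every $i$. The resulting structure is still tamed by $\omega_t$.

Finally, subtract from the connection on $L_i$ the form $(\nabla\sigma_i)^{0,1}/\sigma_i$, computed for the new structure. This form is smooth because it vanishes near $V_i$. Afterwards $\nabla\sigma_i$ is complex linear everywhere.
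\end{proof}

\end{document}
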